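\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{The Hausdorff Dimension of Hubbard Trees and Veins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for a generic parameter $c$ in the boundary of the Mandelbrot set, every nontrivial connected subset of the Julia set has Hausdorff dimension two, and so does every nontrivial connected subset of the Mandelbrot set containing $c$. The first statement extends to every stratum of polynomials in every degree, and the second to all Multibrot sets. We also prove Tiozzo's conjecture that core entropy gives the dimension of the external angles along every vein of the Mandelbrot set.
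\end{abstract}

\maketitle

\section{Introduction}

A point of a polynomial Julia set is \emph{biaccessible} if at least two external rays land on it. For a postcritically finite polynomial $f$ of degree $d$ these are, up to a countable set, the points of the Julia set which eventually fall into the Hubbard tree. Thurston observed that their angles form a set of Hausdorff dimension $h(f)/\log d$, where $h(f)$ is the core entropy. So core entropy is the size of the Hubbard tree as seen from infinity. This size is now well understood. It is continuous (\cite{Ti2}, \cite{DS}, \cite{GT}, \cite{Ga}), its local H\"older exponent in the unicritical case was found by Kewarth \cite{Ke}, and it is less than $1$ unless the Julia set is an interval (\cite{BS}, \cite{MS}).

Here we ask how large the tree itself is as a subset of the plane, and how large its counterparts in parameter space, the veins, are. Shishikura \cite{Sh} proved that the boundary of the Mandelbrot set has Hausdorff dimension two, and that so does the Julia set of a generic parameter on that boundary. This was extended to other families in \cite{Ta} and \cite{Mc2}. These results leave open where the dimension lives. The estimates on angles suggest that it is carried by the endpoints, and that the arcs joining them are much smaller. We show that generically the opposite is true: Shishikura's theorem is inherited by all connected subsets.

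Write $f_c(z)=z^d+c$, let $\M_d$ be the connectedness locus of this family, and let $\dim$ denote Hausdorff dimension. More generally, fix local degrees $d_1,\dots,d_k\geqslant 2$ with $\sum (d_i-1)=d-1$. Let $\Lambda\cong\C^k$ be the stratum of monic centered polynomials with marked critical points $c_i$ and:
\[
f'(z)=d\prod_{i=1}^k (z-c_i)^{d_i-1}.
\]
A polynomial is \emph{Misiurewicz} if all of its critical points are strictly preperiodic. Let $\mathcal{B}\subset\Lambda$ be the closure of the set of Misiurewicz polynomials. For $k=1$ this is $\partial\M_d$, and for $k=d-1$ it is the support of the bifurcation measure \cite{DF}. A property is \emph{generic} if it holds on a dense $G_\delta$ set.

\begin{theorem}
\label{dynthm}
Fix $d\geqslant 2$ and a stratum. For generic $f\in\mathcal{B}$, every connected subset $E$ of the Julia set with more than one point satisfies:
\[
\dim E=2.
\]
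In fact the biaccessible points in $E$ already have dimension two. Moreover, for every $s<2$, the Misiurewicz polynomials whose Hubbard tree has dimension greater than $s$ are dense in $\mathcal{B}$.
\end{theorem}

The Julia set of a Misiurewicz polynomial has dimension less than two. So, in contrast with core entropy, the dimension of the Hubbard tree is discontinuous at every Misiurewicz parameter.

In parameter space we call a point biaccessible if at least two parameter rays land on it.

\begin{theorem}
\label{parthm}
Fix $d\geqslant 2$. For generic $c\in\partial\M_d$, every connected set $E\subset\M_d$ containing $c$ and at least one other point satisfies:
\[
\dim E=2.
\]
The biaccessible points of $\M_d$ have dimension two in every open set which meets $\partial\M_d$.
\end{theorem}

By work of Kahn and Riedl (see \cite{Ri}), each dyadic tip of the Mandelbrot set $\M=\M_2$ is joined to $0$ by an arc in $\M$, its vein. The proof of theorem \ref{parthm} shows that the dimensions of these arcs come arbitrarily close to two.

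Finally we measure veins from infinity. For $c\in\M$ let $P(c)$ be the set of angles of all pairs of parameter rays which land together and separate $c$ from $0$. Any vein from $0$ to $c$ passes through all of these landing points. Tiozzo \cite{Ti1} proved that along the real axis and the principal veins the angles landing between $0$ and $c$ have dimension $h(c)/\log 2$, and conjectured that this holds along every vein. We confirm this in the following form.

\begin{theorem}
\label{veinthm}
For every $c\in\M$:
\[
\dim P(c)=\frac{h(c)}{\log 2}.
\]
\end{theorem}

Section \ref{background} recalls standard material. Section \ref{thicksection} introduces thick arcs, whose dimension survives perturbation. The main construction is in sections \ref{sectorsection} and \ref{spiralsection}. Close to a parabolic parameter with $q$ petals we find Hubbard trees which wind around a fixed point in a very tight spiral, and which contain about as many small copies of this spiral as area allows. That perturbed parabolic points create dimension is the idea of \cite{Sh}, and the use of many petals is from \cite{Mc1}. The new difficulty is to place the resulting Cantor set on a single arc of a tree whose combinatorics is degenerating. We do this by measuring everything along one periodic ray, which also removes the need for Fatou coordinates.

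Sections \ref{juliasection} and \ref{multibrotsection} prove theorems \ref{dynthm} and \ref{parthm}. They use McMullen's universality theorem \cite{Mc2}, and the transfer to parameter space and the Baire argument follow \cite{Sh}. Section \ref{veinsection}, which needs only section \ref{background}, proves theorem \ref{veinthm}.

\section{Background}
\label{background}

General references for this section are \cite{DH} and \cite{Mi1}.

\subsection{Rays}
\label{rays}

Let $f$ be monic of degree $d$, with filled Julia set $K(f)$ and Julia set $J(f)$. We write $R_f(\theta)$ for the external ray of angle $\theta$, and $R_f(\theta,t)$ for its point with B\"ottcher coordinate $e^{2\pi(t+i\theta)}$. We call $t$ the potential, and omit $f$ when it is fixed. A \emph{ray pair} is the union of two rays which land at the same point, together with that point, its \emph{vertex}.

If $K(f)$ is connected then $\Psi(t+i\theta)=R(\theta,t)$ is holomorphic on the right half plane and $f(\Psi(w))=\Psi(dw)$. For $w=t+i\theta$ with $t\leqslant 1$, the Koebe theorems give the following, with constants independent of $f$:
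\begin{enumerate}
\item[(K1)] $t|\Psi'(w)|\asymp\dist(\Psi(w),K(f))$.
\item[(K2)] $|\Psi'|$ changes by a bounded factor within a bounded hyperbolic distance of $w$.
\item[(K3)] For $a\leqslant 1/2$, the image of the disk $B(w,at)$ contains the disk of radius $at|\Psi'(w)|/4$ about $\Psi(w)$.
\end{enumerate}

\begin{lemma}
\label{landinglemma}
Suppose that for $c$ in an open set the points $R_{f_c}(\theta,t)$ are defined for all $t>0$, and converge locally uniformly to $x(c)$ as $t\to0$. If $c_1$ is an isolated zero of $c-x(c)$, then the parameter ray of angle $\theta$ lands at $c_1$.
\end{lemma}

\begin{proof}
By Hurwitz's theorem $c-R_{f_c}(\theta,t)$ has a zero which tends to $c_1$ as $t\to0$. By definition such a zero is the point of potential $t$ on the parameter ray.
\end{proof}

\subsection{Misiurewicz Polynomials}

Let $f$ be Misiurewicz. Then all cycles are repelling and $J=K(f)$ is a dendrite. Every ray $R(\theta)$ lands, at a point $\gamma(\theta)$ which depends continuously on $\theta$. Distinct points $a,b\in J$ are joined by a unique arc $[a,b]\subset J$. Arcs are always assumed to be nondegenerate. We use the following facts.
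\begin{enumerate}
\item[(M1)] Each sector between adjacent rays landing at $x$ contains exactly one component of $J\setminus\{x\}$. In particular each point of $(a,b)$ is the vertex of a ray pair separating $a$ from $b$.
\item[(M2)] Two arcs from $x$ into the same component of $J\setminus\{x\}$ share an initial segment. If the interior of an arc contains no critical point of $f^n$, then $f^n$ is injective on the arc.
\item[(M3)] Only finitely many periodic points are branch points of $J$, since these are vertices of the Hubbard tree \cite{Po}.
\item[(M4)] Some iterate of any arc $I$ contains a critical point.
\end{enumerate}
For (M4), cover $J$ by $m$ small subcontinua. Each of them meets an arc in a connected set. So if $f^n$ is injective on $I$, then $I$ is a union of $m$ connected sets with small images under $f^n$. Since $f$ expands its orbifold metric, this cannot hold for all $n$.

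\subsection{Hyperbolic Sets}
\label{hyperbolicsets}

Let $f$ be Misiurewicz. A \emph{hyperbolic set} is a compact set $X\subset J$ with $f(X)\subset X$ which contains no critical point. By \cite{Ma}, $f$ is uniformly expanding on $X$. For $g$ near $f$ there is therefore a holomorphic motion $\iota_g:X\to J(g)$ with $\iota_f=\mathrm{id}$ and $g\circ\iota_g=\iota_g\circ f$, whose image contains no critical point. It has two standard properties.
\begin{enumerate}
\item[(H1)] For each $\nu<1$ and all $g$ close enough to $f$, the maps $\iota_g$ and their inverses are uniformly $\nu$-H\"older (see \cite{Sh}).
\item[(H2)] If $\gamma(\theta)\in X$, then $R_g(\theta,t)$ is defined for all $t>0$ and tends to $\iota_g(\gamma(\theta))$ as $t\to0$, uniformly in $\theta$ and in $g$ near $f$.
\end{enumerate}
Recall why (H2) holds. In an adapted metric, the inverse branches of $g$ along $\iota_g(X)$ contract balls of a fixed radius. For a small fixed $t_0$, the ray segments with potentials in $[t_0,d^2t_0]$ lie in these balls for $f$, hence also for nearby $g$. The rest of each ray is obtained by pulling back.

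\section{Thick Arcs}
\label{thicksection}

Throughout this section $f$ is Misiurewicz and $0<s<2$.

\begin{definition}
An arc $[a,b]\subset J(f)$ is $s$-thick if $(a,b)$ contains a compact set $Y$ which lies in a hyperbolic set and has $\dim Y>s$. A point is $s$-thick if every arc starting at it is $s$-thick. The polynomial $f$ is $s$-thick if every arc in $J(f)$ is $s$-thick.
\end{definition}

\begin{lemma}
\label{pullbacklemma}
If $f^n$ maps an arc $I$ homeomorphically onto an $s$-thick arc, then $I$ is $s$-thick. If every critical point has an $s$-thick iterate, then $f$ is $s$-thick.
\end{lemma}

\begin{proof}
The preimage of $Y$ in $I$ has dimension greater than $s$. This remains true after removing small enough neighborhoods of the critical points of $f^n$, and what is left lies in a hyperbolic set.

For the second claim, by (M4) any arc contains a point $x$ such that some $f^n(x)$ is $s$-thick. By (M2), $f^n$ is injective on a short subarc starting at $x$, and the first claim applies.
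\end{proof}

An arc of $J(f)$ need not persist when $f$ is perturbed, but the ray pairs crossing it along $Y$ do.

\begin{lemma}
\label{stabilitylemma}
Suppose $[a,b]\subset J(f)$ is $s$-thick. If $(g,a',b')$ is close enough to $(f,a,b)$, then $\dim\iota_g(Y)>s$ and every point of $\iota_g(Y)$ is the vertex of a ray pair of $g$ separating $a'$ from $b'$. In particular, every connected subset of $K(g)$ containing $a'$ and $b'$ contains $\iota_g(Y)$.
\end{lemma}

\begin{proof}
The dimension estimate is (H1). By (M1) each $y\in Y$ is the vertex of a ray pair separating $a$ from $b$. The union of $Y$ and all rays landing on it is a closed set which misses $a$ and $b$. By (H2) it moves continuously with $g$, so it stays outside fixed disks about $a$ and $b$. Thus each of our ray pairs continues to separate these two disks. Finally, a ray pair meets $K(g)$ only at its vertex.
\end{proof}

\begin{corollary}
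\label{stabilitycor}
\mbox{}
\begin{enumerate}
\item Let $f$ be $s$-thick and $\eta>0$. For all $g$ near $f$, the biaccessible points in any connected subset of $K(g)$ of diameter greater than $\eta$ have dimension greater than $s$.
\item Let $p$ be an $s$-thick periodic point of $f$. Its continuation $p(g)$ is $s$-thick for all Misiurewicz $g$ near $f$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Suppose $g_n\to f$ and $E_n\subset K(g_n)$ are counterexamples. Choose $a_n,b_n\in E_n$ with $|a_n-b_n|\geqslant\eta$. Along a subsequence they converge to distinct points $a,b\in K(f)$. This contradicts lemma \ref{stabilitylemma}.

(2) Let $r$ be the period. Choose a small disk $U$ about $p$ such that, for all $g$ near $f$, the branch $\kappa$ of $g^{-r}$ fixing $p(g)$ is univalent near $\overline U$ and maps $\overline U$ into $U$. As in (1), for Misiurewicz $g$ near $f$ every arc of $J(g)$ from $p(g)$ to $\partial U$ is $s$-thick. Any arc starting at $p(g)$ leaves $\kappa^n(U)$ for some $n$. So $g^{rn}$ maps an initial segment of it homeomorphically onto an arc from $p(g)$ to $\partial U$, and lemma \ref{pullbacklemma} applies.
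\end{proof}

\section{Sector Estimates}
\label{sectorsection}

Here we define a sequence of unicritical Misiurewicz polynomials and show that part of their geometry is uniform along the sequence.

Fix $d\geqslant2$ and $q\geqslant3$, and put $D=d^q$ and $\theta_*=1/(D-1)$. We use the following from the theory of orbit portraits (\cite{Mi2} for $d=2$, \cite{EMS} in general). The parameter rays of angles $\theta_*$ and $d\theta_*$ land at a common point $c_*$, and $f_{c_*}$ has a fixed point with multiplier $e^{2\pi i/q}$. For $c$ in the open wake between these rays, the $q$ dynamical rays of angles $d^i\theta_*$ land, locally uniformly in $c$, at a repelling fixed point $\alpha$. As $c\to c_*$, the point $\alpha$ tends to the parabolic point.

For $j\geqslant0$ define:
\[
\theta_j=\theta_*+(1-\theta_*)D^{-j}.
\]
Then $\theta_0=1$, $\theta_1=2/D<d\theta_*$, and $D\theta_j=1+\theta_{j-1}$. For $N\geqslant1$ let $c=c(N)$ be the landing point of the parameter ray of angle $\theta_N$. It is a Misiurewicz parameter in the wake, and $\gamma(\theta_N)=c$. Put:
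\[
f=f_c,\qquad F=f^q,\qquad z_j=\gamma(\theta_j),\qquad \beta=\gamma(0).
\]
Thus $F(z_j)=z_{j-1}$, $z_N=c$ and $z_0=\beta$. In this section and the next, \emph{all constants, including those implied by $\asymp$, depend only on $d$ and $q$}.

Let $\Gamma$ be the union of $\alpha$ and the $q$ rays landing there. It cuts the plane into open sectors $S_0,\dots,S_{q-1}$, where $S_i$ runs from the angle $d^i\theta_*$ to the angle $d^{i+1}\theta_*$. For $i<q-1$, $f$ maps $\overline{S_i}$ homeomorphically onto $\overline{S_{i+1}}$. We have $z_j\in S_0$ for $j\geqslant1$, while $0,\beta\in S_{q-1}$.

The rays of angles $(k+\theta_N)/d$ land at $0$. They cut the plane into $d$ sectors, each mapped conformally onto $\C\setminus\overline{R(\theta_N)}$. Let $V$ be the closed sector from $\theta_N/d$ to $(1+\theta_N)/d$. Comparing angles, its interior contains $c$ and $\alpha=\gamma((1+\theta_*)/d)$, and $\beta\notin V$. Let $g$ be the branch of $f^{-1}$ on $\C\setminus\overline{R(\theta_N)}$ which fixes $\beta$, and define:
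\[
\Omega_k=g^k(S_{q-1}),\qquad y_k=g^k(\alpha),\qquad A=[\beta,c).
\]
Since $g(\alpha)\neq\alpha$, we have $g(\Gamma)=\omega\Gamma$ for a $d$-th root of unity $\omega\neq1$. The connected set $\overline{\Omega_1}$ contains $\beta$ and misses $\Gamma$, so $\overline{\Omega_1}\subset\Omega_0$. Hence the $\Omega_k$ are nested sectors containing $\overline{R(0)}$, and $\partial\Omega_k$ is a ray pair with vertex $y_k$. Their angles shrink to $0$, so no other ray lands at $\beta$. Finally, for $j\geqslant1$ let $W_j$ be the component of $F^{-j}(\Omega_1)$ containing $z_j$. It contains $R(\theta_j)$.

\begin{lemma}
\label{combinatoricslemma}
\mbox{}
\begin{enumerate}
\item $g(A)=[\beta,0)\subset A$, and $A\cap\Omega_1=[\beta,y_1)$.
\item The only postcritical point in $\Omega_1$ is $\beta$.
\item The sets $W_j$ are pairwise disjoint and contained in $S_0$.
\item For all $j>N$ we have $z_j\in(\alpha,c)\subset A$.
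\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ray pairs $\partial V$ and $\partial\Omega_1$ both separate $\beta$ from $c$. So $A$ passes through their vertices $0$ and $y_1$, and meets them nowhere else.

(2) The postcritical points in $S_{q-1}$ are $\beta$ and the points $f^{q-1}(z_j)$ with $1\leqslant j\leqslant N$. Each of them is mapped into $S_0$ or to $\beta$. But $f$ maps $\Omega_1$ injectively onto $S_{q-1}$.

(3) The set $\Gamma$ is invariant and misses $\Omega_1$, so it misses $W_j$. As $z_j\in S_0$ we get $W_j\subset S_0$. If $i<j$, then $F^i(W_i)=\Omega_1$ is disjoint from $F^i(W_j)=W_{j-i}$.

(4) The point $f^{q-1}(z_j)$ has angle $(1+\theta_{j-1})/d$. So it lies in $V$ for $j>N$, it is $0$ for $j=N+1$, and it is outside $V$ for $j=N$. Thus $0$ lies between $\alpha$ and $f^{q-1}(c)$. Pulling back to $S_0$ gives $z_{N+1}\in(\alpha,c)$.

The map $F$ is injective on the set of $x\in J\cap\overline{S_0}$ with $f^{q-1}(x)\in V$. This set contains all $z_j$ with $j>N$, as well as the arc $[\alpha,z_{N+1}]$, whose image is $[\alpha,c]$. Therefore $z_j\in(\alpha,c)$ implies $z_{j+1}\in(\alpha,z_{N+1})$, and we conclude by induction. Lastly $\alpha\in A$ since $\Gamma$ separates $\beta$ from $c$.
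\end{proof}

As $N$ grows the rays in $\Gamma$ become very wild. Nevertheless they stay away from $\Omega_1$. The proof uses the observation that a periodic ray can be close to the Julia set only where it is nearly periodic pointwise, which is familiar from \cite{DH} and \cite{PZ}.

\begin{lemma}
\label{distancelemma}
There is a constant $C$ such that $\dist(\overline{\Omega_1},\Gamma)\geqslant 1/C$ for all $N$.
\end{lemma}

\begin{proof}
It is enough to bound $\dist(\omega\Gamma,\Gamma)$ from below. Suppose that along a sequence of values of $N$ we have $z\in\Gamma$ and $z'\in\omega\Gamma$ with $|z-z'|\to0$. The angles of $\Gamma$ and $\omega\Gamma$ form disjoint finite sets which do not depend on $N$. Hence $z$ and $z'$ eventually have potential less than $1$, and by (K1) and (K3) their distances to $J$ tend to $0$. The rays in $\Gamma$ are fixed by $F$, so (K1) and (K2) give:
\[
|F(x)-x|\leqslant C\dist(x,J)
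\]
for all $x\in\Gamma$ of potential at most $1$. We apply this to $z$ and to $\omega^{-1}z'$.

Pass to a subsequence with $c\to c_\infty\in\partial\M_d$ and $z,z'\to w$. Then both $w$ and $\omega^{-1}w$ are fixed by $f_{c_\infty}^q$. They have the same image, so they coincide and $w=0$. But the critical point cannot be periodic for a parameter in $\partial\M_d$.
\end{proof}

We now compare pullbacks of $\Omega_1$ with the steps of an orbit on the periodic ray. For $j\geqslant1$ put:
\[
\zeta_j=R(\theta_*,D^{-j}),\qquad \xi_j=R(\theta_j,D^{-j}),\qquad \delta_j=|F(\zeta_j)-\zeta_j|.
\]
Note that $F(\zeta_{j+1})=\zeta_j$. Let $w_j=D^{-j}+i\theta_*$ and $w_j'=D^{-j}+i\theta_j$. These points are at bounded hyperbolic distance from each other, so (K2) and (K3) give:
\[
\delta_j\asymp D^{-j}|\Psi'(w_j)|\asymp D^{-j}|\Psi'(w_j')|.
\]
Differentiating $F^j(\Psi(w))=\Psi(D^jw)$ at $w_j'$, and using $|\Psi'(1)|\asymp1$, we obtain:
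\begin{equation}
\label{derivative}
F^j(\xi_j)=R(0,1),\qquad |(F^j)'(\xi_j)|\asymp 1/\delta_j.
\end{equation}

\begin{lemma}
\label{koebelemma}
There are a constant $\eta>0$ with $B(y_2,\eta)\subset\Omega_1\setminus\overline{R(0)}$, and compact connected sets $\Delta_j\subset W_j$, with the following properties.
\begin{enumerate}
\item $\Delta_j$ contains $z_j$ and $\xi_j$, and $\diam\Delta_j\leqslant C\delta_j$.
\item Every branch of $F^{-j}$ from $B(y_2,\eta)$ into $W_j$ takes values in $\Delta_j$, and the modulus of its derivative is everywhere $\asymp\delta_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q=[\beta,y_2]\cup\{R(0,t)\mid t\leqslant1\}$. This is a uniformly bounded connected subset of $\overline{\Omega_2}$. We have $f(Q)\subset\overline{\Omega_1}$ and $f(\partial\Omega_1)\subset\Gamma$. Similarly $f^2(y_2)\in\Gamma$ and $f^2(\overline{R(0)})\subset\Omega_1$. Since $f$ is uniformly Lipschitz on bounded sets, lemma \ref{distancelemma} gives a constant $\eta>0$ with:
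\[
\dist(Q,\partial\Omega_1)\geqslant2\eta,\qquad \dist(y_2,\overline{R(0)})\geqslant2\eta.
\]
The connected set $Q$ is covered by a bounded number of disks of radius $\eta$ centered on it. So its $\eta$-neighborhood has bounded hyperbolic diameter in $\Omega_1$. Let $\phi:\mathbb{D}\to\Omega_1$ be conformal with $\phi(0)=\beta$. There is then a constant $\varrho<1$ such that $\phi(\{|u|\leqslant\varrho\})$ contains this neighborhood. As $\dist(\beta,\partial\Omega_1)\asymp1$, we have $|\phi'(u)|\asymp1$ for $|u|\leqslant\varrho$.

By lemma \ref{combinatoricslemma}(2), $F^j:W_j\to\Omega_1$ can be branched only over $\beta$. Its degree $e$ is the local degree at $z_j$, which is $1$ for $j\leqslant N$ and $d$ for $j>N$. Hence there is a conformal map $\psi_j:\mathbb{D}\to W_j$ with:
\[
F^j(\psi_j(u))=\phi(u^e).
\]
Let $\Delta_j=\psi_j(\{|u|^e\leqslant\varrho\})$. It contains $z_j$ and $\xi_j$. At $u=\psi_j^{-1}(\xi_j)$ we have $|u|\asymp1$, because $|R(0,1)-\beta|\asymp1$. So \eqref{derivative} gives $|\psi_j'(u)|\asymp\delta_j$ at this point, and by the Koebe distortion theorem on all of $\{|u|^e\leqslant\varrho\}$. This proves (1). The branches in (2) have the form $\psi_j\circ(\phi^{-1})^{1/e}$, and $|\phi^{-1}|\asymp1$ on $B(y_2,\eta)$. This proves (2).
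\end{proof}

Let $T_j$ be the union of $\Delta_j$, the equipotential arc from $\zeta_j$ to $\xi_j$ with angles in $[\theta_*,\theta_j]$, and the ray segment from $\zeta_j$ to $\zeta_{j+1}$. It is compact and connected, and by (K2) and lemma \ref{koebelemma}:
\begin{equation}
\label{diameter}
\diam T_j\leqslant C\delta_j\leqslant C^2|\zeta_j-\alpha|.
\end{equation}

\begin{lemma}
\label{convergencelemma}
We have $|\zeta_N-\alpha|\geqslant1/C$, and $c\to c_*$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Consider a subsequence along which $c\to c_\infty\in\partial\M_d$. By \eqref{diameter} we have $|c-\zeta_N|\leqslant C\delta_N$. So if $\delta_N\to0$, then the critical value of $f_{c_\infty}$ is periodic, and hence so is the critical point. This is impossible. Thus $\delta_N$ is bounded below, which gives the first claim.

If $c_\infty\neq c_*$ then $c_\infty$ lies in the open wake, where $R(\theta_*)$ lands locally uniformly. Then $|\zeta_N-\alpha|\to0$, contradicting the first claim.
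\end{proof}

\section{Spirals in the Hubbard Tree}
\label{spiralsection}

We keep the notation of section \ref{sectorsection}. Let $\rho=F'(\alpha)$ and put:
\[
\epsilon=|\rho-1|,\qquad \tau=\epsilon^{2/q},\qquad n=\lfloor\epsilon^{-2}\rfloor.
\]
We have $\epsilon>0$, and $\epsilon\to0$ as $N\to\infty$ by lemma \ref{convergencelemma}. The next lemma says that near $\alpha$ the ray turns at speed $\epsilon$ but moves inward only at speed $\epsilon^2$.

\begin{lemma}
\label{spirallemma}
For all large $N$ there is an $m>N$ such that $|\zeta_j-\alpha|\leqslant C\tau$ for all $j\geqslant m$, and $\delta_j\asymp\epsilon\tau$ for $m\leqslant j<m+n$.
\end{lemma}

\begin{proof}
We begin with a well known use of the holomorphic index formula (compare \cite{BE}). The multipliers $\mu$ of the $D$ fixed points of $F$ in $\C$ satisfy $\sum 1/(1-\mu)=0$. Taking real parts gives:
\[
\sum_\mu\frac{|\mu|^2-1}{|\mu-1|^2}=D.
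\]
All terms are positive, so $|\rho|\leqslant1+D\epsilon^2$.

The multiplier $\lambda=f'(\alpha)$ tends to $e^{2\pi i/q}$, so $\lambda^k-\lambda$ is bounded away from zero for $2\leqslant k\leqslant q$. We can therefore remove the terms of these orders from the Taylor series of $f$ at $\alpha$ by a polynomial change of coordinate with bounded coefficients. This gives a coordinate $u$ on a disk of fixed radius about $\alpha$, uniformly bi-Lipschitz in $z$ and vanishing at $\alpha$, in which:
\[
F(u)=\rho u+O(|u|^{q+1}).
\]
For $|u|\leqslant\tau$ the error is $O(\epsilon^2|u|)$. Hence in this range:
\[
|F(u)|\leqslant(1+C\epsilon^2)|u|,\qquad |F(u)-u|\asymp\epsilon|u|.
\]
Since $\zeta_j\to\alpha$, there is a least $m$ such that $\zeta_j\in\{|u|\leqslant\tau\}$ for all $j\geqslant m$. Lemma \ref{convergencelemma} gives $m>N$ for large $N$. The point $\zeta_{m-1}=F(\zeta_m)$ has $|u|>\tau$. So for $m\leqslant j<m+n$:
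\[
\tau\geqslant|u(\zeta_j)|\geqslant\tau(1+C\epsilon^2)^{-n}\geqslant e^{-C}\tau,
\]
and therefore $\delta_j\asymp\epsilon\tau$.
\end{proof}

\begin{proposition}
\label{mainprop}
For every $d\geqslant2$ and $s<2$ there is an $s$-thick Misiurewicz polynomial $z^d+c$ with infinitely many biaccessible periodic points.
\end{proposition}

\begin{proof}
Choose $q\geqslant 3$ with $2q/(q+2)>s$, and let $N$ be large.

The critical values of $f^2$ stay away from $\alpha$, since for $f_{c_*}$ they lie in the Fatou set. So there is a constant $r>0$ such that the branch $\sigma$ of $f^{-2}$ with $\sigma(\alpha)=y_2$ maps $B(\alpha,2r)$ into $B(y_2,\eta)$, with $|\sigma'|\asymp1$. Let $B$ be the closed disk of radius $r$ about $\alpha$, and put:
\[
T=\{\alpha\}\cup\bigcup_{j\geqslant m}T_j.
\]
By \eqref{diameter} and lemma \ref{spirallemma}, $T$ is a compact connected subset of $B$.

We claim that $\sigma=g^2$ on $T$. The closed ray $\overline{R(\theta_N)}$ lies in $W_N$, so it misses $\alpha$ and every $\Delta_j$ with $j>N$. It also misses the remaining arcs of $T$, whose angles lie in $[\theta_*,\theta_N)$. Its image $\overline{R(d\theta_N)}$ lies in $S_1$, while $T\subset\overline{S_0}$. Hence $g^2$ is defined near $T$. The two branches $\sigma$ and $g^2$ agree at $\alpha$, and $T$ is connected, which proves the claim. By lemma \ref{combinatoricslemma}(1) it follows that:
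\begin{equation}
\label{intoarc}
\sigma(T\cap A)\subset(A\cap\Omega_1)\setminus\{\beta\}=(\beta,y_1).
\end{equation}

Let $j\geqslant m$. By lemma \ref{combinatoricslemma}, the arc $[z_j,\alpha]$ lies in $A$ and ends outside $W_j$. Let $I_j$ be its initial segment up to the first point of $\partial W_j$. The only critical point of $F^j$ in $W_j$ is $z_j$, and $\partial\Omega_1\cap J=\{y_1\}$. So $F^j$ maps $I_j$ homeomorphically onto $[\beta,y_1]$. The slit domain $\Omega_1\setminus\overline{R(0)}$ is simply connected and contains no postcritical point. Let $\chi_j$ be the branch of $F^{-j}$ on it which sends $(\beta,y_1)$ into $I_j$, and define:
\[
\Phi_j=\chi_j\circ\sigma:B(\alpha,2r)\to\Delta_j,\qquad m\leqslant j<m+n.
\]
By lemmas \ref{koebelemma} and \ref{spirallemma}, these are $n$ univalent maps with $|\Phi_j'|\asymp\epsilon\tau$. By the Koebe distortion theorem:
\[
|\Phi_j(x)-\Phi_j(x')|\asymp\epsilon^{1+2/q}|x-x'|\qquad\text{for }x,x'\in B.
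\]
They are therefore contractions of $B$ into itself, and their images are disjoint by lemma \ref{combinatoricslemma}(3). Their limit set $Y$ is a Cantor set, and by \cite[proposition 9.7]{Fa}:
\[
\dim Y\geqslant\frac{\log n}{\log(C\epsilon^{-1-2/q})}.
\]
As $N\to\infty$ the right hand side tends to $2q/(q+2)$. Fix $N$ so large that $\dim Y>s$.

By \eqref{intoarc}, $\Phi_j(T\cap A)\subset\Delta_j\cap I_j\subset T\cap A$. The set $T\cap A$ is nonempty, and it is compact since $c\notin T$. Hence it contains $Y$, and so $Y\subset(\beta,c)$. Since $\Phi_j$ is a univalent branch of $f^{-(qj+2)}$, the forward orbit of $Y$ is a finite union of compact sets containing no critical point. Thus $[\beta,c]$ is $s$-thick. The fixed points of compositions of the $\Phi_j$ give infinitely many biaccessible periodic points.

By lemma \ref{pullbacklemma} all the arcs $g^k([\beta,0])$ are $s$-thick. They shrink to $\beta$, by the Schwarz lemma applied to $g:\Omega_0\to\Omega_0$. Only one ray lands at $\beta$, so by (M1) and (M2) every arc starting at $\beta$ contains one of them. Hence $\beta=F^N(c)$ is $s$-thick, and lemma \ref{pullbacklemma} shows that $f$ is $s$-thick.
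\end{proof}

\section{Generic Julia Sets}
\label{juliasection}

In this section we prove theorem \ref{dynthm}. Fix a stratum $\Lambda\cong\C^k$. We perturb a Misiurewicz polynomial twice, first to create a thick periodic point, and then to make all critical points land on it.

Let $f_0\in\Lambda$ be Misiurewicz. Choose $n_i$ such that $p_i=f_0^{n_i}(c_i)$ is periodic, and for $f$ near $f_0$ put:
\[
G_i(f)=f^{n_i}(c_i)-p_i(f),\qquad 1\leqslant i\leqslant k.
\]
Then $f_0$ is an isolated zero of $G=(G_1,\dots,G_k)$. Indeed, the zeros of $G$ lie in an algebraic subset of $\Lambda$ on which all critical orbits are finite. This set is bounded, since the connectedness locus is compact \cite{BH}, and hence it is finite.

\begin{lemma}
\label{targetlemma}
Let $p$ be a periodic point of $f_0$ which is not postcritical. Arbitrarily close to $f_0$ there are Misiurewicz polynomials $f\in\Lambda$ all of whose critical points are eventually mapped to $p(f)$.
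\end{lemma}

\begin{proof}
Iterated preimages of $p$ are dense in $J(f_0)$, and each of them moves holomorphically with $f$. Choose one close to $p_i$, and pull it back $n$ times by the inverse branch of the return map which fixes $p_i(f)$. This gives iterated preimages $x_{i,n}(f)$ of $p(f)$ which converge to $p_i(f)$ uniformly near $f_0$. An isolated zero of a holomorphic map to $\C^k$ from a domain in $\C^k$ persists under small perturbations. So the equations $f^{n_i}(c_i)=x_{i,n}(f)$ have solutions tending to $f_0$.
\end{proof}

We need the following form of McMullen's universality theorem \cite[theorems 1.1, 3.1 and 4.1]{Mc2}. Recall that a marked critical point is active if its iterates do not form a normal family of functions of the parameter.

\begin{theorem}
\label{universality}
Let $f_t$ be a holomorphic family of polynomials over a disk, with marked critical points, at least one of which is active. There are an integer $e\geqslant2$ and an active critical point with the following property. For every $\xi\in\M_e$ and $K>1$, an iterate of some $f_t$ has a polynomial-like restriction about this critical point which is $K$-quasiconformally conjugate to $z^e+\xi$ near the filled Julia sets.
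\end{theorem}

Here $K$ can be taken close to $1$ because the rescaled iterates in \cite{Mc2} converge to $z^e+\xi$ uniformly on compact sets.

\begin{proposition}
\label{densityprop}
For every $s<2$, the $s$-thick Misiurewicz polynomials are dense in $\mathcal{B}$.
\end{proposition}

\begin{proof}
Let $f_0$ be as above. The set $\{G_2=\dots=G_k=0\}$ has dimension at least one at $f_0$, so it contains an arbitrarily small nonconstant holomorphic disk through $f_0$. On this disk $c_2,\dots,c_k$ remain preperiodic to repelling cycles, while $G_1$ has an isolated zero. So $c_1$ is the only active critical point.

Let $e$ be given by theorem \ref{universality}. Choose $K>1$ with $Ks<2$, and let $z^e+\xi$ be a $Ks$-thick polynomial from proposition \ref{mainprop}. We obtain a polynomial $f_1$ in our disk, which is Misiurewicz, and a small Julia set $J'\subset J(f_1)$. The conjugacy decreases dimension by at most a factor of $K$. It sends a hyperbolic set to a compact set which is invariant under an iterate of $f_1$ and contains no critical point of that iterate, and such a set lies in a hyperbolic set for $f_1$. Hence every arc in $J'$ is $s$-thick.

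Infinitely many periodic points are interior points of arcs in $J'$. By (M3) we can choose one of them, $p$, which is neither postcritical nor a branch point of $J(f_1)$. Then $J(f_1)\setminus\{p\}$ has two components, and an arc of $J'$ runs from $p$ into each. By (M2), $p$ is $s$-thick.

Apply lemma \ref{targetlemma} to $f_1$ and $p$. By corollary \ref{stabilitycor}(2) and lemma \ref{pullbacklemma}, the resulting polynomials are $s$-thick once they are close enough to $f_1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{dynthm}]
The Hubbard tree of an $s$-thick polynomial has dimension greater than $s$, so the last claim follows from proposition \ref{densityprop}.

Consider the set of $f\in\Lambda$ such that, in every connected subset of $K(f)$ of diameter greater than $1/n$, the biaccessible points have dimension greater than $2-1/n$. Let $\mathcal{U}_n$ be its interior. By corollary \ref{stabilitycor}(1), $\mathcal{U}_n$ contains all $(2-1/n)$-thick polynomials. So $\mathcal{U}_n\cap\mathcal{B}$ is open and dense in the compact set $\mathcal{B}$. By Baire's theorem the intersection of these sets is a dense $G_\delta$, and each of its elements has the required property.
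\end{proof}

\section{Generic Parameters}
\label{multibrotsection}

We return to the family $z^d+c$ and prove theorem \ref{parthm}. For a Misiurewicz parameter, $R(0)$ is the only ray landing at $\beta=\gamma(0)$. Call such a parameter $c_0$ a \emph{tip} if its critical orbit contains $\beta$. In that case a single dynamical ray $R(\theta_0)$ lands at $c_0$, and so does the parameter ray of angle $\theta_0$.

A parameter ray pair with angles $0<\theta^-<\theta^+<1$ bounds an open \emph{wake}, which contains the parameter rays with angles in $(\theta^-,\theta^+)$.

\begin{lemma}
\label{wakelemma}
Let $c_0$ be a tip. Let $\mathcal{W}_n$ be wakes containing $c_0$ whose angles tend to $\theta_0$ and whose vertices tend to $c_0$. Then $\diam(\overline{\mathcal{W}_n}\cap\M_d)\to0$.
\end{lemma}

\begin{proof}
The fiber of $\M_d$ at a Misiurewicz parameter is trivial \cite{Sc}. This means that any other point $b\in\M_d$ is separated from $c_0$ by a curve which avoids both points, and which consists of two rational parameter rays, their landing points, and possibly an arc in the interior of $\M_d$. For large $n$ this curve misses $\overline{\mathcal{W}_n}$. So $\overline{\mathcal{W}_n}$ misses a fixed neighborhood of $b$, and the lemma follows by compactness.
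\end{proof}

\begin{proposition}
\label{transferprop}
Let $c_0$ be a tip for which $\beta$ is $s$-thick, and let $\eta>0$. There are a neighborhood $\mathcal{W}$ of $c_0$ and a set $Z\subset\M_d\cap B(c_0,\eta)$ of biaccessible parameters, with $\dim Z>s$, such that every connected subset of $\M_d$ which meets $\mathcal{W}$ and has diameter greater than $\eta$ contains $Z$.
\end{proposition}

\begin{proof}
Write $f=f_{c_0}$ and suppose $f^k(c_0)=\beta$. Let $\pi$ be the local branch of $f^{-k}$ with $\pi(\beta)=c_0$, and let $\kappa$ be the local branch of $f^{-1}$ fixing $\beta$. By (M2), a short enough initial segment $I$ of $[\beta,0]$ satisfies $\kappa(I)\subset I$ and $\pi(I)\subset[c_0,\beta)$. Since $I$ is $s$-thick, its interior contains a compact set $Y$ with $\dim Y>s$ which lies in a hyperbolic set $X_0$. Put $Y_n=\pi(\kappa^n(Y))$. These subsets of $(c_0,\beta)$ converge to $c_0$ and all have the same dimension as $Y$. The set:
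\[
X=X_0\cup\bigcup_{i=0}^k f^i\Big(\{c_0\}\cup\bigcup_{n\geqslant0}Y_n\Big)
\]
is hyperbolic. Let $\iota_c$ be its holomorphic motion.

The function $c-\iota_c(c_0)$ vanishes at $c_0$. It does not vanish identically, since $c_0\in\partial\M_d$. By Hurwitz's theorem, for large $n$ and every $y\in Y_n$ the equation $c=\iota_c(y)$ has an isolated solution $c(y)\in\M_d$, and $c(y)\to c_0$ uniformly as $n\to\infty$. Since each $\iota_c$ is injective, the parameters $c(y)$ are distinct from each other and from $c_0$.

Let $y,y'\in Y_n$ and write $c=c(y)$, $c'=c(y')$. The functions $c\mapsto\iota_c(y')$ are uniformly bounded, hence uniformly Lipschitz near $c_0$. Thus:
\[
|\iota_c(y)-\iota_c(y')|\leqslant|c-c'|+|\iota_{c'}(y')-\iota_c(y')|\leqslant C|c-c'|.
\]
Given $\nu<1$, (H1) now gives $|y-y'|\leqslant C'|c-c'|^\nu$ for large $n$. Therefore $\dim c(Y_n)\geqslant\nu\dim Y$, which is greater than $s$ if $\nu$ is close to $1$.

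By (M1), each $y\in Y_n$ is the vertex of a ray pair with angles $0<\theta^-<\theta_0<\theta^+<1$. These angles tend to $\theta_0$ uniformly as $n\to\infty$, because $\gamma^{-1}(c_0)=\{\theta_0\}$. By (H2) and lemma \ref{landinglemma}, the parameter rays of angles $\theta^\pm$ both land at $c(y)$. They bound a wake $\mathcal{W}(y)$ containing $c_0$.

Using lemma \ref{wakelemma}, fix $n$ so large that $Z=c(Y_n)$ has dimension greater than $s$ and $\diam(\overline{\mathcal{W}(y)}\cap\M_d)<\eta$ for all $y\in Y_n$. The angles of the points of $Y_n$ are bounded away from $\theta_0$. So for $y'\in Y_{n'}$ with $n'$ large, $\mathcal{W}=\mathcal{W}(y')$ lies in all of these wakes. A connected subset of $\M_d$ which meets $\mathcal{W}$ and has diameter greater than $\eta$ must leave each $\mathcal{W}(y)$, and it can only do so through the vertex $c(y)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{parthm}]
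Fix $s<2$. By proposition \ref{densityprop} the $s$-thick parameters are dense in $\partial\M_d$. Such a parameter is either a tip or, by lemma \ref{targetlemma} with $p=\beta$, a limit of tips. By corollary \ref{stabilitycor}(2), the tips for which $\beta$ is $s$-thick are therefore dense in $\partial\M_d$. Proposition \ref{transferprop} now gives the claim about biaccessible points.

Let $\mathcal{V}_n$ be the interior, relative to $\partial\M_d$, of the set of $c$ such that every connected subset of $\M_d$ which contains $c$ and has diameter greater than $1/n$ has dimension greater than $2-1/n$. By proposition \ref{transferprop}, $\mathcal{V}_n$ is dense. Every point of the dense $G_\delta$ set $\bigcap_n\mathcal{V}_n$ has the required property.
\end{proof}

\section{Entropy Along Veins}
\label{veinsection}

Finally we take $d=2$ and prove theorem \ref{veinthm}. We use three known facts.
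\begin{enumerate}
\item[(V1)] Exactly two parameter rays land at the root of a hyperbolic component of period at least two, and they bound its wake. Their angles are periodic. For the center of the component, the dynamical rays with these angles land on the boundary of the Fatou component containing the critical value. If exactly two rays land at each point of a repelling cycle of $f_c$, then the shortest arc of angles cut out by these ray pairs is the arc of such a wake, and $c$ lies in that wake. See \cite{Mi2} and \cite{Sc}.
\item[(V2)] If $c$ is Misiurewicz, then the dynamical rays with angles in $P(c)$ land at biaccessible points of $J(f_c)$. Hence $\dim P(c)\leqslant h(c)/\log2$. See \cite{Th} and \cite{Ti1}.
\item[(V3)] Core entropy is continuous on $\M$, constant on interior components, and continuous and nondecreasing along the combinatorial arc from $0$ to any $c$ \cite{DS}. Hyperbolic components are dense in this arc. So if $h(c)>0$, then $h(c)$ is the supremum of $h(c')$ over the centers $c'$ whose closed wake contains $c$.
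\end{enumerate}

The first lemma turns dynamical ray pairs into parameter ray pairs throughout a wake.

\begin{lemma}
\label{pairlemma}
Let $\mathcal{W}$ be the wake of a hyperbolic component, with open arc of angles $A$, and let $c'\in\mathcal{W}$ be a center. Suppose that the rays of $f_{c'}$ with angles $\theta,\theta'\in A$ land together, and that $2^k\theta,2^k\theta'\notin A$ for all $k\geqslant1$. Then the parameter rays of angles $\theta$ and $\theta'$ land together in $\mathcal{W}$.
\end{lemma}

\begin{proof}
For $c\in\mathcal{W}\setminus\M$ the external angle of the critical value lies in $A$. So for all $c\in\mathcal{W}$ the dynamical rays of angles $\theta,\theta'$ meet no precritical point, and they move holomorphically over $\mathcal{W}$. By the $\lambda$-lemma \cite{MSS} they land at a common point $x(c)$, locally uniformly in $c$. Since $x(c')\neq c'$, the zeros of $c-x(c)$ are isolated.

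Every accumulation point of the parameter ray of angle $\theta$ is one of these zeros or is the vertex of $\mathcal{W}$. The accumulation set is connected, so the ray lands. By (V1) it does not land at the vertex. So it lands at a zero, and by lemma \ref{landinglemma} the parameter ray of angle $\theta'$ lands there too.
\end{proof}

\begin{proposition}
\label{veinprop}
Let $c'$ be a center with $h(c')>0$. The angles of the parameter ray pairs which separate the closed wake of $c'$ from $0$ form a set of dimension at least $h(c')/\log2$.
\end{proposition}

\begin{proof}
Let $f=f_{c'}$ and $0<b<h(c')$. The edges of the Hubbard tree form a Markov partition. So for some $n$ there are an edge $I$ and $m>e^{nb}$ disjoint closed subarcs of its interior, each mapped homeomorphically onto $I$ by $f^n$. The points whose $f^n$-orbits stay in these subarcs form a Cantor set $Y_0\subset J(f)$, on which $f^n$ is conjugate to the full shift on $m$ symbols. Let $Y=\bigcup_{i<n}f^i(Y_0)$. Then $f(Y)=Y$ and periodic points are dense in $Y$. The forward images of any nonempty relatively open subset of $Y$ cover $Y$.

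No orbit in $Y$ meets a vertex of the tree. So exactly two rays land at each $y\in Y$, one on each side of the tree, and their angles depend continuously on $y$. Let $A(y)$ be the shorter open arc between them, which has length $|A(y)|<1/2$, and let $S(y)$ be the corresponding open sector. Any two of these sectors are nested or disjoint.

If $|A(f(y))|\leqslant|A(y)|$, then $S(f(y))$ contains the critical value. Indeed, otherwise it would pull back univalently to a sector at $y$ with half the angular width. Let $y^*$ minimize $|A(y)|$ over $Y$. Take a periodic orbit in $Y$ which passes close to $y^*$ but does not contain it, and let $p$ minimize $|A(y)|$ over this orbit. Then both $S(y^*)$ and $S(p)$ contain the critical value, so $\overline{S(y^*)}\subset S(p)$. By the choice of orbit we can make $|A(p)|$ as close to $|A(y^*)|$ as we like.

Let $U=Y\cap S(p)$, a neighborhood of $y^*$ in $Y$. If $|A(p)|<2|A(y^*)|$, then for every $y\in U$ the arcs $A(y)$ and $A(y^*)$ must overlap, and so:
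\begin{equation}
\label{nested}
A(y^*)\subset A(y)\subset A(p).
\end{equation}
In particular $U$ shrinks to $y^*$ as $|A(p)|\to|A(y^*)|$. Let $Z$ be the set of points of $Y$ whose forward orbit never enters $U$. The points of $Y_0$ which enter $U$ in fewer than $n$ steps lie in a small neighborhood of a fixed finite set. Forbidding a fixed number of sufficiently long words changes the entropy of a full shift arbitrarily little. So we can choose $p$ such that $f|_Z$ has entropy greater than $b$. By \cite{Fu}, the angles of the rays landing on $Z$ then form a set of dimension greater than $b/\log2$.

Every point of $Z$ is an iterate of a point of $U$. Considering the last visit to $U$, it is an iterate of a point of:
\[
Z'=\{y\in U\mid f(y)\in Z\}.
\]
Hence the angles of the rays landing on $Z'$ also have dimension greater than $b/\log2$.

By (V1), $A(p)$ is the arc of a wake containing $c'$. For $y\in Z'$, the two angles of $y$ lie in $A(p)$ and never return to it. By lemma \ref{pairlemma} they are the angles of a parameter ray pair in this wake. By \eqref{nested} the sector $S(y)$ contains the critical value, so the two angles of the root of $c'$ lie in $\overline{A(y)}$. They lie in $A(y)$, because the angles of $y$ are not periodic. By (V1) the vertex of our parameter ray pair is not the root of $c'$. So the pair separates the closed wake of $c'$ from $0$. Letting $b\to h(c')$ completes the proof.
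\end{proof}

\begin{proof}[Proof of theorem \ref{veinthm}]
Proposition \ref{veinprop} and (V3) give $\dim P(c)\geqslant h(c)/\log2$.

For the upper bound, first let $c\in\partial\M$ and choose Misiurewicz parameters $c_n\to c$. A ray pair which separates $c$ from $0$ also separates $c_n$ from $0$ for all large $n$. Hence:
\[
P(c)\subset\bigcup_{k}\bigcap_{n\geqslant k}P(c_n).
\]
By (V2) and the continuity of $h$, each of these intersections has dimension at most $h(c)/\log2$.

If $c$ is in the interior of $\M$, choose distinct points $a,a'$ on the boundary of its component. A ray pair has only one vertex, so $P(c)\subset P(a)\cup P(a')$. Since $h(a)=h(a')=h(c)$, the upper bound holds for $c$ as well.
\end{proof}

\end{document}
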